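\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\qedsymbol}{$\blacksquare$}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!| #1 |\!|\!|}

\begin{document}

\begin{center}
\textbf{\LARGE A proof of nonlinear Landau damping for stellar discs with softened gravity}\\[0.4cm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}\textbf{Abstract}\end{center}

The Vlasov equation in the plane is the standard model of a flat galaxy. This paper studies its dynamics near a stationary axisymmetric disc. If the disc has no growing or neutral mode, spiral disturbances are expected to die out by Landau damping. We prove this for the nonlinear equation, for all time, and for small Gevrey perturbations without any symmetry. The pair potential is assumed to be smooth, as softened gravity is, and the stars are assumed to move on eccentric orbits with a nondegenerate frequency map. The gravitational potential converges at a stretched exponential rate to that of a nearby stationary disc.

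There are two obstacles. The first is that the continuous spectrum of the linearized equation fills the imaginary axis. As in Chiba's theory of the Kuramoto model, it is removed by restricting the resolvent to test functions which are regular in the frequency variable. The second is that a disc has no translation invariance, so that one pulse of the field acts on all radial harmonics and can restart a chain of echoes. We control the echoes by two symmetries of the unperturbed motion, a dilation of time and a change of the rotating frame.
\\[0.2cm]
\textbf{Keywords}: Landau damping; Vlasov equation; inhomogeneous equilibria; continuous spectrum; generalized resolvent; echoes; stellar discs

\tableofcontents

\section{Introduction}

Plasmas, populations of oscillators and galaxies can all relax without collisions, because their members move with different frequencies. For a flat galaxy, the distribution $f(t,x,v)$ of stars with position $x\in\R^2$ and velocity $v\in\R^2$ obeys the Vlasov equation
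\begin{equation}\label{vlasov}
\partial_tf+\{f,H[f]\}=0,\qquad H[f]=\frac{|v|^2}{2}+V(x)+\Phi[f](x),
\end{equation}
where $\{f,g\}=\nabla_xf\cdot\nabla_vg-\nabla_vf\cdot\nabla_xg$ and
\[
\Phi[f](x)=\iint W(x,y)f(y,v)\,dy\,dv .
\]
Here $V$ is the potential of a fixed halo and $W$ is the pair potential. A customary choice in disc dynamics is the \textit{softened gravity}
\begin{equation}\label{soft}
W(x,y)=-\bigl(|x-y|^2+\ell_0^2\bigr)^{-1/2},
\end{equation}
in which $\ell_0>0$ accounts for the thickness of the disc \cite{BT}.

A \textit{stationary disc} is a solution of the form $f_0=F(H_0,L)$, where $H_0=H[f_0]=|v|^2/2+\Psi(|x|)$ and $L=x_1v_2-x_2v_1$. Differential rotation winds a perturbation of $f_0$ into a tighter and tighter spiral, whose potential should fade away. Lynden-Bell \cite{LB} proposed damping of this kind for stellar systems, and its linear theory for discs goes back to \cite{Kal,LBK}. The nonlinear question is the following.
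\\[0.2cm]
\textbf{Damping problem for stellar discs}

Suppose that a stationary disc has no growing or neutral mode. Does every sufficiently small and smooth perturbation, axisymmetric or not, relax as $t\to\infty$ to a nearby stationary disc?
\\[0.2cm]
We answer this question affirmatively under three assumptions. Fix $s>1$ and an annulus $D=\{r_1\le|x|\le r_2\}$ with $r_1>0$. A function $u$ is called \textit{Gevrey} if
\[
\|u\|_{s,\Lambda}:=\sup_\alpha\frac{\|\partial^\alpha u\|_\infty}{\Lambda^{|\alpha|}\,|\alpha|!^{\,s}}<\infty\quad\text{for some }\Lambda>0 .
\]

\noindent\textbf{(A1)} $V$ and $W$ are smooth, and Gevrey on $D$ and $D\times D$. They are invariant under rotations: $V(R_\varphi x)=V(x)$ and $W(R_\varphi x,R_\varphi y)=W(x,y)$.

\noindent\textbf{(A2)} There is an open set $\cO\subset\R^2$ such that, for $(E,L)\in\cO$, the function $E-\Psi(r)-L^2/(2r^2)$ has exactly two zeros $r_-<r_+$ in $[r_1,r_2]$. They are simple and interior, and the function is positive between them. The profile $F$ is Gevrey with compact support in $\cO$, and $f_0=0$ for $x\notin D$.

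\noindent\textbf{(A3)} Let $\omega_r>0$ be the radial frequency and $\omega_\varphi$ the mean angular velocity of the orbit with integrals $(E,L)$. The map $(E,L)\mapsto\omega=(\omega_r,\omega_\varphi)$ is a diffeomorphism of $\cO$ onto its image.
\\[0.2cm]
Put $\cA=\{(x,v)\,|\,x\in D,\ (H_0,L)\in\cO\}$ and $\cL=\{\,\cdot\,,H_0\}$. The response of the disc to a potential $u$ is
\begin{equation}\label{response}
K(t)u=\Phi\bigl[e^{-t\cL}\{u,f_0\}\bigr],\qquad \widehat K(\lambda)=\int_0^\infty e^{-\lambda t}K(t)\,dt .
\end{equation}
For Gevrey $u$, the integral will be shown to converge when $\mathrm{Re}\,\lambda\ge0$. We call $f_0$ \textit{linearly stable} if $u=\widehat K(\lambda)u$ has no nonzero Gevrey solution on $D$ for any $\lambda$ with $\mathrm{Re}\,\lambda\ge0$.

\begin{thm}[nonlinear Landau damping]\label{main}
Assume (A1)--(A3) and that $f_0$ is linearly stable. Fix a compact set $\cA_0\subset\cA$, a number $\Lambda>0$ and $0<\gamma<1/s$. There are positive constants $\delta_0,C_0,C_1,\dots$ with the following property. Let $\eta_0$ be supported in $\cA_0$ with $\delta:=\|\eta_0\|_{s,\Lambda}\le\delta_0$. Then the solution of (\ref{vlasov}) with $f(0)=f_0+\eta_0$ stays supported in a compact subset of $\cA$, and there is a stationary disc $f_\infty$ with $\|f_\infty-f_0\|_\infty\le C_0\delta$ such that, for all $j\ge0$ and $t\ge0$:

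(i) $\|\Phi[f(t)]-\Phi[f_\infty]\|_{C^j(D)}\le C_j\delta e^{-t^\gamma}$.

(ii) If $\mathcal T_t$ is the flow of $H[f_\infty]$, there is a smooth function $g_\infty$ with $\|f(t)\circ\mathcal T_t-g_\infty\|_{C^j}\le C_j\delta e^{-t^\gamma}$.

(iii) $f(t)$ converges weakly to $f_\infty$, which is the average of $g_\infty$ over the invariant tori.
\end{thm}

The hypotheses hold for light discs in H\'enon's isochrone halo. Let $E_c(L)$ denote the energy of the circular orbit with angular momentum $L$.

\begin{thm}[discs in the isochrone halo]\label{iso}
Let $V=-1/(1+\sqrt{1+|x|^2})$ and let $W$ be given by (\ref{soft}). Let $F\ge0$ be Gevrey with compact support in $\{L>0,\ E_c(L)<E<0\}$. For every sufficiently small $a\ge0$ there is a stationary disc $f_0=aF(H_0,L)$ which satisfies all hypotheses of Thm.\ref{main}.
\end{thm}

We add some comments on the scope of these results.
\\
$\bullet$ In Thm.\ref{main} the disc need not be light, and the perturbation need not have any symmetry. The support may be crossed by infinitely many resonances $k\cdot\omega=0$, $k\in\mathbf Z^2$, as it is in Thm.\ref{iso}. The case $a=0$ of Thm.\ref{iso} is a relaxation theorem for small data.
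\\
$\bullet$ A solution of $u=\widehat K(\lambda)u$ with $\mathrm{Re}\,\lambda>0$ gives a growing mode of the linearized equation (Sec.4.1).
\\
$\bullet$ If $V=0$ and $W$ is given by (\ref{soft}), translations of the disc are neutral modes. They disappear for perturbations invariant under $R_{2\pi/\ell}$ with $\ell\ge2$. The theorem applies to such perturbations, with stability required only in that class: replace $W(x,y)$ by the average of $W(x,R_{2\pi j/\ell}\,y)$ over $j$.
\\
$\bullet$ Nothing is proved here for the unsoftened kernel $\ell_0=0$, for discs which contain circular orbits, or for degenerate frequency maps such as Kepler's.
\\

We now recall earlier work and describe the method.

Near spatially homogeneous states on a torus, nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}, and the proof was simplified and extended in \cite{BMM,GNR}. Inhomogeneous equilibria are among the open problems listed by Bedrossian \cite{Bed}, and most results on them are linear. Examples are Despr\'es \cite{Des}, Faou, Horsin and Rousset \cite{FHR} for the one dimensional Hamiltonian mean field (HMF) model, Barr\'e and Yamaguchi \cite{BY} in several dimensions, and Had\v zi\'c \textit{et al.} \cite{HRSS,HS} for gravitating shells.

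The closest nonlinear result is due to Chaturvedi and Luk \cite{CL}. They treat spherically symmetric data of size $\delta$ in a Kepler potential, supported away from circular orbits, up to times of order $\delta^{-1}(\log\delta^{-1})^{-2}$. They also raise the question of a global result for Gevrey data. Their kernel is Newtonian and their data have finite regularity, so our theorem does not contain theirs. See also Faou, Rousset and Seetohul \cite{FRS} for large time dynamics of the HMF model, and Eo \cite{Eo} for the Einstein--Vlasov system. Global results for small data are known when the orbits are chaotic \cite{CHR}, where mixing has a different origin. We know of no earlier nonlinear damping theorem, valid for all time and without symmetry, near a confined equilibrium with two independent orbital frequencies.

Our linear theory has a counterpart in Chiba's proof of the Kuramoto conjecture \cite{Chi}. There, as here, the linear operator is a multiplication by the frequency plus a mean field term, and its continuous spectrum lies on the imaginary axis. Chiba regards the resolvent as a map from test functions, regular in the frequency, to generalized functions. The continuous spectrum is then no longer singular, stability is decided by the singularities which remain, and the nonlinear problem can be posed in a topology whose bounded sets are relatively compact. Our treatment of the resolvent is similar. Since a disc has compact support, our test functions are Gevrey rather than holomorphic, and the resolvent extends up to the axis rather than across it.

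In the Kuramoto model the frequency of an oscillator never changes. The frequencies of a star do change, and this produces echoes. A pulse of the field at time $\tau$ acts on a harmonic $l\in\mathbf Z^2$ of the orbital motion. It returns in another harmonic $k$ at the time $t$ with $kt+l\tau=0$, multiplied by a factor of order $\delta\,(t-\tau)$. On a torus, the new pulse acts only on the harmonics $\pm k$, so a chain of echoes descends and stops. In a disc it acts on all radial harmonics, and the chain can apparently go on for ever.

The observation behind our proof is that an echo preserves two products: time multiplied by the temporal frequency $k\cdot\omega$, and time multiplied by the azimuthal wave number $k_\varphi$. If $k_\varphi\ne0$, then $|k_\varphi|\ge1$. If $k_\varphi=0$ and $k\neq0$, then $|k\cdot\omega|\ge\min\omega_r>0$. In either case the chain must stop. To turn this into estimates, we measure the potential by powers of $t\partial_t$ and $t\partial_\varphi$.

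Several devices are borrowed. The field $t\partial_\varphi$ plays the role of the gliding regularity of \cite{MV}, and paying for echoes with a decreasing radius of regularity is also from \cite{MV}. Angle variables adapted to the final potential are used in \cite{CL}. Dilating the spectral variable is familiar from the theory of resonances \cite{AC}.

The rest of the paper runs as follows. In Sec.2, the problem is reduced to an equation for the potential. In Sec.3, the two symmetries and the function space are introduced. Sec.4 contains the linear theory, and Sec.5 the nonlinear estimates. Both theorems are proved in Sec.6.

\section{Disc model in angle-frequency variables}

We write $\jp\xi=1+|\xi|$ and $z=(x,v)$. Positive constants $C$ and $c$ depend only on the data of Thm.\ref{main} and on the parameters fixed in Sec.3. In particular, they do not depend on $t$ or on the order of a derivative.

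A family of functions, possibly with values in a Banach space, is \textit{uniformly Gevrey} if it is bounded in one norm $\|\cdot\|_{s,\Lambda}$. Gevrey functions are stable under products, composition, the implicit function theorem and the solution of ordinary differential equations on bounded time intervals \cite{Kom1,Kom2}. The resulting bounds depend only on the bounds for the data and, for implicit functions, for the inverse Jacobian. Since $s>1$, Gevrey cutoff functions exist. We often use
\begin{equation}\label{opt}
\inf_{j\ge0}\,C^jj!^s\xi^{-j}\le C'e^{-c\,\xi^{1/s}},\qquad \xi>0 .
\end{equation}
It shows that Fourier coefficients and Fourier transforms of Gevrey functions decay like $e^{-c|k|^{1/s}}$.

Let $B$ be the Banach space of smooth functions on $D$ with
\[
\|u\|:=\sup_{j\ge0}\frac{\|\nabla^ju\|_\infty}{\Lambda_0^j\,j!^s}<\infty .
\]
Here $\nabla^ju$ is normed as a multilinear form, so that rotations are isometries of $B$. Since $(i+j)!\le2^{i+j}i!j!$, we can fix $\Lambda_0$ so large that
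\[
w(z):=W(\,\cdot\,,x)
\]
is a $B$-valued Gevrey function of $z$. Then $\Phi[f]=\int wf\,dz$.

\subsection{Coordinates}

The final potential is unknown. We therefore work with $H_U=H_0+U$, where $U\in B$ is real, radial and small. Put $f_U=F(H_U,L)$. From now on $\cL=\{\,\cdot\,,H_U\}$.

\begin{lem}\label{coord}
There are open sets $G'\Subset G''\Subset G\Subset\omega(\cO)$ and a number $\nu_0>0$, with $\omega_r\ge2\nu_0$ on $G$, such that the following holds for all small $U$. There are coordinates $Z_U:\T^2\times G\to\cA$, $(\theta,\omega)\mapsto z$, such that

(i) $\cL=\omega\cdot\partial_\theta$, and the rotation $R_\varphi$ is the shift of $\theta_\varphi$ by $\varphi$.

(ii) For an invertible symmetric matrix $b(\omega)$ and $\cJ=|\det b|^{-1}$,
\[
\{f,g\}=\partial_\theta f\cdot b\,\partial_\omega g-b\,\partial_\omega f\cdot\partial_\theta g,\qquad dz=\cJ(\omega)\,d\theta\,d\omega .
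\]

(iii) $Z_U$, $b$ and $\cJ$ are uniformly Gevrey, and they depend continuously on $U$ in the $C^\infty$ topology.

(iv) $\cA_0$ and the supports of $f_0$ and $f_U$ lie in $Z_U(\T^2\times G')$.
\end{lem}

\begin{proof}
On relatively compact subsets of $\cO$, the properties of the orbits in (A2) and (A3) persist for small $U$. The pericentre is a simple zero, and the radial period is a return time to a transversal section. Hence both are uniformly Gevrey in $(E,L)$, and so is $\omega$. Define $Z_U(\theta,\omega)$ as the point reached after time $\theta_r/\omega_r$ from the pericentre with polar angle $\theta_\varphi-\omega_\varphi\theta_r/\omega_r$. These are the classical angles conjugate to the actions $J=(J_r,L)$, and $\omega=\partial H_U/\partial J$ \cite[Ch.3]{BT}. Thus (i) and (ii) hold with $b=\partial^2H_U/\partial J^2$. Part (iii) follows from the construction, and (iv) holds if $G'$ is large enough.
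\end{proof}

Let $X(\theta,\omega)$ be the position component of $Z_U$. A subscript $k=(k_r,k_\varphi)\in\mathbf Z^2$ denotes a Fourier coefficient in $\theta$. We split $w=\overline w+\widetilde w$, where $\overline w(\omega)$ is the average over $\theta$. Rotation invariance of $W$ gives
\begin{equation}\label{cov}
w_k(\omega)(R_\varphi x)=e^{-ik_\varphi\varphi}\,w_k(\omega)(x).
\end{equation}
In particular, $\overline w(\omega)$ is a radial function.

\subsection{Equation for the potential}

Let $m(t)\in B$ be real and continuous for $t>0$, with $\|m(t)\|\le\eps e^{-t^\gamma}$. Let $f$ solve the linear equation
\begin{equation}\label{lin}
\partial_tf+\{f,H_U+m(t)\}=0,\qquad f(0)=f_0+\eta_0 .
\end{equation}
Define the \textit{profile} $h$ and the function $P$ by
\[
h(t)=e^{t\cL}f(t)-f_U,\qquad P(t,\theta,\omega)=e^{t\cL}m(t)=m\bigl(t,X(\theta+\omega t,\omega)\bigr).
\]
Then
\begin{equation}\label{prof}
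\partial_th=-\{f_U+h,P\}.
\end{equation}
Along the characteristics of (\ref{prof}), $|\dot\omega|\le C\eps e^{-t^\gamma}$. Hence, for small $\eps$, $h$ exists for all $t$ and is supported in $\T^2\times G''$. Since
\[
f_U-f_0=U\int_0^1\partial_EF(H_0+yU,L)\,dy,
\]
the function $h(0)=\eta_0+f_0-f_U$ has Gevrey norm at most $C(\delta+\|U\|)$, with a fixed radius.

Integrate (\ref{prof}) in time and insert the result into $\Phi[f(t)]=\int(e^{t\cL}w)(f_U+h(t))\,dz$. By the identity $\int g_1\{g_2,g_3\}\,dz=\int g_2\{g_3,g_1\}\,dz$, we obtain
\begin{equation}\label{duh}
\Phi[f(t)]-\Phi[f_0]=\Gamma(U)+\int\overline w\,\eta_0\,dz+S(t)+(K_U*m)(t)+N(t)+Q(t).
\end{equation}
Here $*$ is the convolution on $[0,t]$, and
\begin{align*}
\Gamma(U)&=-\int\widetilde wf_0\,dz, &
S(t)&=\int(e^{t\cL}\widetilde w)\,h(0)\,dz,\\
K_U(t)u&=\int(e^{t\cL}\widetilde w)\,\{u,f_U\}\,dz, &
Q(t)&=\int_0^t\!\!\int h(\tau)\{\overline w,P(\tau)\}\,dz\,d\tau,
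\end{align*}
\[
N(t)=\int_0^t\!\!\int h(\tau)\,\{e^{t\cL}\widetilde w,P(\tau)\}\,dz\,d\tau .
\]
Since $\{u,f_U\}$ has zero average in $\theta$, one may replace $\widetilde w$ by $w$ in $K_U$. Thus $K_0$ is the operator $K$ of (\ref{response}). The operators $K_U(t)$ commute with rotations. The function $f$ solves (\ref{vlasov}) if the right hand side of (\ref{duh}) equals $U+m(t)$.

\section{Symmetries and function spaces}

\subsection{Dilation and rotating frames}

For a parameter $p=(\mu,\beta)$ near $p_0=(1,0)$, define
\[
m^p(t,x)=m(\mu t,R_{\beta t}x),\qquad \omega^p=\frac{\omega+(0,\beta)}{\mu},\qquad h^p(t,\theta,\omega)=h(\mu t,\theta,\omega^p).
\]
The first rule applies to any $B$-valued function of time, and the last one to any function of $(t,\theta,\omega)$. By Lemma \ref{coord} (i),
\begin{equation}\label{Pp}
P^p(t,\theta,\omega)=m^p\bigl(t,X(\theta+\omega t,\omega^p)\bigr).
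\end{equation}
The rapidly varying argument $\theta+\omega t$ does not depend on $p$. Therefore differentiation in $p$ produces no power of $t$ other than those in
\[
\cD^nm(t):=\partial_p^nm^p(t)\big|_{p=p_0}=t^{|n|}\partial_t^{n_1}\partial_\varphi^{n_2}m(t),\qquad n=(n_1,n_2).
\]

Fix $\sigma>s$ and $0<\kappa<1$ such that
\[
\gamma<\gamma_1:=\frac{1-\kappa}{\sigma},
\]
and put $M_j=j!^\sigma$. For $m\in C^\infty((0,\infty)\times D)$, define
\begin{equation}\label{norm}
\nn m=\max\left\{\sup_{t>0}e^{t^\gamma}\|m(t)\|,\ \ \sup_{t>0,\,n}\frac{\|\cD^nm(t)\|}{M_{|n|}\jp t^{\kappa|n|-7}}\right\}.
\end{equation}
If $\nn m<\infty$, Taylor's formula shows that $m^p(t)\in B$ is smooth in $p$, with derivatives bounded on bounded time intervals.

Since $\sigma>s$, for fixed $C$ and $i$ we have
\begin{equation}\label{absorb}
C^j(j+i)!^s\le C'M_j\quad\text{for all }j .
\end{equation}

\begin{lem}\label{comb}
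For all $j\ge0$,
\[
\sum_{i=0}^j\binom jiM_iM_{j-i}\le CM_j,\qquad \sum_{i=1}^j\binom jiM_iM_{j+1-i}\le C(j+1)M_j .
\]
\end{lem}

\begin{proof}
The first sum equals $M_j\sum_i\binom ji^{1-\sigma}$, and $\binom ji\ge2^{\min(i,j-i)}$. The second is at most $(j+1)^\sigma M_j\sum_{i=1}^j\binom{j+1}{i}^{1-\sigma}$. Now use the symmetry $i\leftrightarrow j+1-i$ and the bound $\binom{j+1}i\ge(j+1)2^{i-1}/i$ for $1\le i\le(j+1)/2$.
\end{proof}

The lemma also applies to Leibniz sums over multi-indices, because $\sum_{|\alpha'|=i}\binom{\alpha}{\alpha'}=\binom{|\alpha|}{i}$.

\subsection{Phase mixing}

\begin{lem}\label{mix}
Let $g$ range over a uniformly Gevrey family supported in $\T^2\times G''$, and put $S_g(t)=\int(e^{t\cL}\widetilde w)\,g\,dz$. Then, uniformly in small $U$ and in $p$ near $p_0$,
\[
\|\partial_p^nS_g^p(t)\|\le C^{|n|+1}|n|!^s\,e^{-ct^{1/s}} .
\]
\end{lem}

\begin{proof}
By (\ref{cov}) and the substitution $\omega\to\omega^p$,
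\[
S_g^p(t)=\frac{(2\pi)^2}{\mu^2}\sum_{k\ne0}\int(w_kg_{-k}\cJ)(\omega^p)\,e^{ik\cdot\omega t}\,d\omega .
\]
The phase does not depend on $p$. After $\partial_p^n$ and $j$ derivatives in $\omega$, the amplitude is bounded by $C^{|n|+j+1}|n|!^sj!^s\jp k^{-3}$. Integrate by parts $j$ times in the direction of $k$, and use (\ref{opt}).
\end{proof}

Taking $g=h(0)$ and using (\ref{absorb}), we find
\begin{equation}\label{S}
\nn S\le C(\delta+\|U\|).
\end{equation}
Next, take $g=\{u,f_U\}$ with $\|u\|\le1$. Define $K^p(t)u=\mu S_g^p(t)$ and $K^{[n]}(t)=\partial_p^nK^p(t)|_{p=p_0}$. In operator norm,
\begin{equation}\label{Kn}
\|K^{[n]}(t)\|\le C^{|n|+1}|n|!^s\,e^{-ct^{1/s}} .
\end{equation}
Since $K_U$ commutes with rotations,
\begin{equation}\label{convp}
(K_U*m)^p=K^p*m^p .
\end{equation}

\section{Linear stability theory}

\subsection{Generalized resolvent}

The linearization of (\ref{vlasov}) at $f_0$ is $\partial_t\eta=T\eta$, where $T\eta=-\cL\eta+\{\Phi[\eta],f_0\}$ and $U=0$. The spectrum of $\cL$ on $L^2(\cA)$ is the whole imaginary axis. Let $g$ be a test function as in Lemma \ref{mix}, with zero average in $\theta$. For large $\mathrm{Re}\,\lambda$, applying $\Phi(\lambda+\cL)^{-1}$ to $(\lambda-T)\eta=g$ gives
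\[
\Phi\bigl[(\lambda-T)^{-1}g\bigr]=\bigl(I-\widehat K_0(\lambda)\bigr)^{-1}\widehat S_g(\lambda).
\]
By Lemma \ref{mix}, $\widehat S_g$ and $\widehat K_0$ extend smoothly to the imaginary axis. Hence the only possible singularities in $\mathrm{Re}\,\lambda\ge0$ are the points where $I-\widehat K_0(\lambda)$ is not invertible. If $u=\widehat K_0(\lambda)u\ne0$ and $\mathrm{Re}\,\lambda>0$, then $(\lambda+\cL)^{-1}\{u,f_0\}$ is an eigenfunction of $T$. Singularities on the axis correspond to the resonance poles on the axis in \cite{Chi}. From now on $f_0$ is assumed to be linearly stable.

\begin{prop}\label{res}
The operator $I-\widehat K_0(0)$ is invertible on $B$. For small $U$, the solution of $y-K_U*y=\Xi$ is $y=\Xi+\mathcal R_U*\Xi$, where $\|\mathcal R_U(t)\|\le Ce^{-ct^{1/s}}$.
\end{prop}

\begin{proof}
The operator $K_0(t)$ maps the unit ball of $B$ into a multiple of the closed absolutely convex hull of the compact set $\{W(\cdot,y)\,|\,y\in D\}$. So $K_0(t)$ and $\widehat K_0(\lambda)$ are compact. By linear stability and the Fredholm alternative, $I-\widehat K_0(\lambda)$ is invertible for $\mathrm{Re}\,\lambda\ge0$.

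We have $K_U'(t)u=-S_{\cL\{u,f_U\}}(t)$, so both $K_U$ and $K_U'$ are $O(e^{-ct^{1/s}})$. One integration by parts gives
\begin{equation}\label{Khat}
\|\partial_\lambda^j\widehat K_U(\lambda)\|\le C^{j+1}j!^s\jp\lambda^{-1},\qquad \mathrm{Re}\,\lambda\ge0 .
\end{equation}
Thus $(I-\widehat K_0)^{-1}$ is bounded on the closed half plane. For each $t$, $K_U(t)\to K_0(t)$ in operator norm as $\|U\|\to0$. By dominated convergence, $\widehat K_U\to\widehat K_0$ uniformly. Therefore $\mathcal G=(I-\widehat K_U)^{-1}$ is bounded uniformly in $\lambda$ and in small $U$.

From $\mathcal G^{(j)}=\mathcal G\sum_{i\ge1}\binom ji\widehat K_U^{(i)}\mathcal G^{(j-i)}$ and induction, $\|\mathcal G^{(j)}\|\le C^{j+1}j!^s$. The $j$-th derivative of $\widehat K_U^2\mathcal G$ is then bounded by $C^{j+1}j!^s\jp\lambda^{-2}$. We may move the contour of the Laplace inversion formula onto the imaginary axis:
\[
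\mathcal R_U(t)=K_U(t)+\frac1{2\pi}\int_\R e^{i\nu t}\,(\widehat K_U^2\mathcal G)(i\nu)\,d\nu .
\]
Repeated integration by parts and (\ref{opt}) complete the proof.
\end{proof}

\subsection{Estimates for the linear response}

\begin{prop}\label{volt}
For small $U$, the solution of $y-K_U*y=\Xi$ satisfies $\nn y\le C\nn\Xi$.
\end{prop}

\begin{proof}
The first bound in (\ref{norm}) follows from Prop.\ref{res} and $t^\gamma\le\tau^\gamma+(t-\tau)^\gamma$.

By (\ref{convp}), $y^p-K^p*y^p=\Xi^p$. On bounded time intervals, the kernel and the right hand side of this Volterra equation are smooth in $p$. Hence so is $y^p$, and
\[
\cD^ny-K_U*\cD^ny=\cD^n\Xi+\sum_{0\ne n'\le n}\binom n{n'}K^{[n']}*\cD^{n-n'}y .
\]
Let $y_j$ be the supremum of $\|\cD^ny(t)\|/(M_j\jp t^{\kappa j-7})$ over $t>0$ and $|n|=j$. For $\tau\le t$ and $j'\le j$, we have $\jp\tau^{\kappa j'-7}\le\jp t^{\kappa j-7}\jp{t-\tau}^7$. Prop.\ref{res} and (\ref{Kn}) therefore give
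\[
y_j\le C\nn\Xi+\sum_{i=1}^jc_{j,i}\,y_{j-i},\qquad c_{j,i}=\binom ji^{1-\sigma}C^{i+1}\,i!^{\,s-\sigma}.
\]
By dominated convergence, $\sum_ic_{j,i}\to0$ as $j\to\infty$. Choose $j_0$ so that this sum is at most $1/2$ for $j\ge j_0$. Finitely many steps give $y_j\le C\nn\Xi$ for $j<j_0$. Induction then gives a bound of the same form for all $j$.
\end{proof}

The next lemma will determine the final potential.

\begin{lem}\label{static}
$\Gamma(U)$ is radial, and $\|\Gamma(U)-\widehat K_0(0)U\|=o(\|U\|)$ as $\|U\|\to0$.
\end{lem}

\begin{proof}
The first claim holds because $\Gamma(U)=\int\overline wf_0\,dz-\Phi[f_0]$. For radial $u$, we have $\{u,f_0\}=\partial_EF\,\{u,H_0\}$. Hence, in the coordinates for $U=0$,
\[
K_0(t)u=-\frac d{dt}\int(e^{t\cL}\widetilde w)\,u\,\partial_EF\,dz,\qquad \widehat K_0(0)u=\int\widetilde w\,u\,\partial_EF\,dz .
\]
In the coordinates for $U$ we have $\int\widetilde wf_U\,dz=0$, so $\Gamma(U)=\int\widetilde w\,(f_U-f_0)\,dz$. Finally, $f_U-f_0=U\partial_EF+O(\|U\|^2)$, and $\widetilde w$ depends continuously on $U$.
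\end{proof}

\section{Nonlinear estimates}

Throughout this section we suppose that
\[
\delta\le\eps,\qquad\|U\|\le\eps,\qquad\nn m\le\eps,
\]
with $\eps$ sufficiently small. We will show that $N$ and $Q$ are of order $\eps^2$.

\subsection{Estimates for the profile}

Let $\alpha=(n,\alpha_\theta,\alpha_\omega)$ be a multi-index for the variables $(p,\theta,\omega)$, and put
\[
d(\alpha)=\kappa|n|+\kappa|\alpha_\theta|+|\alpha_\omega| .
\]
All derivatives below are evaluated at $p=p_0$. The symbol $\nabla$ and the norm $C^3$ refer to $(\theta,\omega)$.

\begin{prop}\label{profile}
For all $\alpha$ and $t$, $\|\partial^\alpha h^p(t)\|_{C^3}\le C\eps M_{|\alpha|}\jp t^{d(\alpha)}$.
\end{prop}

\begin{proof}
By (\ref{prof}),
\begin{equation}\label{transp}
\partial_th^p+\mathbf A\cdot\nabla h^p=-\mathbf A\cdot\nabla f_U^p,\qquad
\mathbf A=\mu^2\bigl(b(\omega^p)\partial_\omega P^p,\,-b(\omega^p)\partial_\theta P^p\bigr).
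\end{equation}
We first estimate $\mathbf A$. For $u\in B$, the function $u(X(\theta,\omega^p))$ is Gevrey in $(p,\theta,\omega)$, with norm at most $C\|u\|$. Replacing $\theta$ by $\theta+\omega t$ costs a factor $C\jp t$ for each derivative in $\omega$. Apply the Leibniz rule to the two occurrences of $p$ in (\ref{Pp}), and use (\ref{absorb}). This gives
\begin{align*}
\|\partial^\alpha P^p\|_{C^4}&\le C\jp t^{|\alpha_\omega|+4}\sum_{n'\le n}\binom n{n'}\|\cD^{n'}m(t)\|\,M_{|\alpha|-|n'|}\\
&\le C\eps M_{|\alpha|}\jp t^{d(\alpha)-3},
\end{align*}
by Lemma \ref{comb}. Since $b$ and $f_U$ are Gevrey, it follows that
\begin{equation}\label{A}
\|\partial^\alpha\mathbf A\|_{C^3}+\|\partial^\alpha(\mathbf A\cdot\nabla f_U^p)\|_{C^3}\le C\eps M_{|\alpha|}\jp t^{d(\alpha)-3}.
\end{equation}

The coefficients of (\ref{transp}) are smooth in $(p,\theta,\omega)$, with derivatives bounded on bounded time intervals. Hence, for fixed $j$, the quantity
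\[
Y(t)=\max_{|\alpha|\le j}\ \sup_{\tau\le t}\frac{\|\partial^\alpha h^p(\tau)\|_{C^3}}{M_{|\alpha|}\jp\tau^{d(\alpha)}}
\]
is finite. Apply $\nabla^i\partial^\alpha$ to (\ref{transp}), with $i\le3$ and $|\alpha|\le j$. Then $(\partial_t+\mathbf A\cdot\nabla)\nabla^i\partial^\alpha h^p$ equals
\[
-\nabla^i\partial^\alpha(\mathbf A\cdot\nabla f_U^p)-[\nabla^i,\mathbf A\cdot\nabla]\partial^\alpha h^p-\sum_{0\ne\alpha'\le\alpha}\binom\alpha{\alpha'}\nabla^i\bigl(\partial^{\alpha'}\mathbf A\cdot\nabla\partial^{\alpha-\alpha'}h^p\bigr).
\]
In the sum, the derivative $\nabla\partial^{\alpha-\alpha'}$ has order $|\alpha|-|\alpha'|+1\le j$ and weight at most $d(\alpha)-d(\alpha')+1$. By (\ref{A}) and the second inequality of Lemma \ref{comb}, the whole expression is bounded by
\[
C\eps M_{|\alpha|}\jp t^{d(\alpha)-2}\bigl(1+(|\alpha|+1)Y(t)\bigr).
\]
For $d\ge0$ we have $\int_0^t\jp\tau^{d-2}d\tau\le3\jp t^d/(d+1)$. Moreover, $d(\alpha)+1\ge\kappa(|\alpha|+1)$, and $\|\partial^\alpha h^p(0)\|_{C^3}\le C\eps M_{|\alpha|}$. Integration along characteristics thus yields $Y\le C\eps+C\eps Y$, with $C$ independent of $j$ and $t$. For small $\eps$, this proves the proposition.
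\end{proof}

\subsection{Echoes}

Let $m_l^p(\tau,\omega)$ be the $l$-th Fourier coefficient of $m^p(\tau,X(\theta,\omega))$, and write $m_l=m_l^{p_0}$. Since $b$ is symmetric,
\begin{equation}\label{bracket}
\{e^{t\cL}w,P(\tau)\}=\sum_{k,l}e^{i(k+l)\cdot\theta+i(kt+l\tau)\cdot\omega}A^{p_0}_{kl},
\end{equation}
where
\[
A^p_{kl}=\mu(t-\tau)(k\cdot bl)\,w_km^p_l+i\,w_k\,(bk)\cdot\partial_\omega m^p_l-i\,m^p_l\,(bl)\cdot\partial_\omega w_k .
\]
Use (\ref{cov}) and the substitutions $\tau\to\mu\tau$, $\omega\to\omega^p$. We obtain
\begin{equation}\label{Np}
N^p(t)=\frac{(2\pi)^2}{\mu}\sum_{k\ne0,\,l}\int_0^t\!\!\int e^{i(kt+l\tau)\cdot\omega}\,h^p_{-k-l}(\tau,\omega)\,(\cJ A^p_{kl})(\omega^p)\,d\omega\,d\tau .
\end{equation}
Again the phase does not depend on $p$.

\begin{lem}\label{echo}
(i) For all $n$ and $t$, $\|\cD^nN(t)\|\le C\eps^2M_{|n|}\jp t^{\kappa|n|+1}$.

(ii) There is $t_0$ such that $\|\cD^nN(t)\|\le C\eps^2M_{|n|}\jp t^{\kappa|n|-7}$ whenever $t\ge t_0$ and $|n|\ge t^{\gamma/2}$.
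\end{lem}

\begin{proof}
By (\ref{opt}), (\ref{absorb}) and Lemma \ref{comb}, at $p=p_0$ we have
\begin{align*}
\|\partial_p^n[w_k(\omega^p)]\|_{C^4_\omega}&\le CM_{|n|}\,e^{-c|k|^{1/s}},\\
\|\partial_p^n[m^p_l(\tau,\omega^p)]\|_{C^4_\omega}&\le C\eps M_{|n|}\jp\tau^{\kappa|n|-7}e^{-c|l|^{1/s}} .
\end{align*}
The same bounds hold in $C^3_\omega$ with $\partial_\omega w_k$ and $\partial_\omega m_l^p$ in place of $w_k$ and $m_l^p$. By Prop.\ref{profile}, $\|\partial_p^nh^p_{-k-l}(\tau)\|_{C^3_\omega}\le C\eps M_{|n|}\jp\tau^{\kappa|n|}$.

Differentiate (\ref{Np}) in $p$, integrate by parts three times in $\omega$, and apply Lemma \ref{comb}. With $\rho=\kappa|n|-7$ and $\ell=|k|+|l|$, this gives
\begin{equation}\label{kernel}
\|\cD^nN(t)\|\le C\eps^2M_{|n|}\sum_{k\ne0,\,l}e^{-c\ell^{1/s}}\int_0^t\frac{\jp\tau^\rho\,\jp{t-\tau}}{\jp{kt+l\tau}^3}\,d\tau .
\end{equation}
Part (i) follows by dropping the denominator.

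For (ii), take $t_0\ge2$ so large that $\rho\ge\kappa t^{\gamma/2}/2$. We split the integral into two regions.

Suppose that $t-\tau\le t/(4\ell)$. If $k+l=0$, then $|kt+l\tau|=|k|(t-\tau)\ge t-\tau$. If $k+l\ne0$, then $|kt+l\tau|\ge\tau-\ell(t-\tau)\ge t/2\ge t-\tau$. Hence this region contributes at most $\jp t^\rho\int_0^t\jp{t-\tau}^{-2}d\tau\le\jp t^\rho$.

In the remaining region, which contains the echoes, $\jp\tau\le\jp t(1-1/(8\ell))$. It contributes at most $\jp t^{\rho+2}e^{-\rho/(8\ell)}$. Comparing $\ell$ with $\rho^{s/(s+1)}$, we see that
\[
\frac c2\,\ell^{1/s}+\frac\rho{8\ell}\ge c'\rho^{1/(s+1)} .
\]
The sum in (\ref{kernel}) is therefore at most $C\jp t^\rho\bigl(1+\jp t^2e^{-c'\rho^{1/(s+1)}}\bigr)$. This is at most $C\jp t^\rho$, because $\rho\ge\kappa t^{\gamma/2}/2$.
\end{proof}

\subsection{Decay of the nonlinear terms}

So far we have only shown that $N$ varies slowly in $t$ and $\varphi$. We now deduce that it decays. This is where the lower bound on $\omega_r$ is used.

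\begin{prop}\label{N}
$\nn N\le C\eps^2$.
\end{prop}

\begin{proof}
On any bounded time interval, the required bounds follow from Lemma \ref{echo} (i). For large $t$ and $|n|\ge t^{\gamma/2}$, they are given by Lemma \ref{echo} (ii). It is then enough to prove that, for large $t$,
\begin{equation}\label{goal}
\|\partial_t^{n_1}\partial_\varphi^{n_2}N(t)\|\le C^{|n|+1}\eps^2e^{-t^\gamma}\quad\text{when }|n|<t^{\gamma/2}.
\end{equation}
Indeed, the case $n=0$ is the first bound in (\ref{norm}), and $(Ct)^{|n|}e^{-t^\gamma}\le\jp t^{-7}$ in this range.

By Lemma \ref{echo} (i), for $t\ge2$, $t/2\le\tau\le3t/2$ and $j_1+j_2=j$,
\begin{equation}\label{slow}
\|\partial_\tau^{j_1}\partial_\varphi^{j_2}N(\tau)\|\le C\eps^2\,t\,(Ct^{\kappa-1})^jM_j .
\end{equation}
We will use the order $j=\lfloor c_0t^{\gamma_1}\rfloor$. Given any constant $C$, we can choose $c_0$ so small that
\begin{equation}\label{choice}
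(Ct^{\kappa-1})^jM_j\le(Cj^\sigma t^{\kappa-1})^j\le e^{-j}.
\end{equation}
Since $\gamma_1>\gamma$, for large $t$ we have $t^2e^{-j}\le e^{-t^\gamma}$ and $j\ge|n|+2$.

Let $\Pi$ be the average over rotations. Put $N_0=\Pi N$ and $N_\perp=N-N_0$. Both satisfy (\ref{slow}).

\textit{Step 1: the non-axisymmetric part.} If $\Pi u=0$, then $u$ is an average of rotations of $\partial_\varphi u$ against a bounded kernel. Hence $\|u\|\le C\|\partial_\varphi u\|$. By (\ref{slow}) and (\ref{choice}),
\[
\|\partial_t^{n_1}\partial_\varphi^{n_2}N_\perp(t)\|\le C^j\|\partial_t^{n_1}\partial_\varphi^{j-n_1}N_\perp(t)\|\le C\eps^2e^{-t^\gamma}.
\]

\textit{Step 2: high frequencies of the axisymmetric part.} Only derivatives in time remain, so we write $n$ for $n_1$. Extend $N_0$ by zero to negative times. In this step and the next, $*$ is the convolution on $\R$.

Take a Gevrey function $\chi$ supported in $[-\nu_0,\nu_0]$ and equal to $1$ on $[-\nu_0/2,\nu_0/2]$. Its inverse Fourier transform $\psi$ satisfies
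\begin{equation}\label{psi}
|\psi^{(n)}(\tau)|\le C^{n+1}e^{-c|\tau|^{1/s}} .
\end{equation}
Take also a Gevrey function $\zeta$ supported in $[1/2,3/2]$ and equal to $1$ on $[3/4,5/4]$. Put $u(\tau)=\zeta(\tau/t)N_0(\tau)$. By (\ref{slow}) and the Leibniz rule, the Fourier transform of $u$ satisfies
\[
\|\widehat u(\nu)\|\le C\eps^2t^2(Ct^{\kappa-1})^jM_j\,|\nu|^{-j}.
\]
Since $u=N_0$ near $t$ and $j\ge n+2$, (\ref{choice}) gives
\[
\|N_0^{(n)}(t)-(\psi^{(n)}*u)(t)\|\le C\int_{|\nu|\ge\nu_0/2}|\nu|^n\|\widehat u(\nu)\|\,d\nu\le C\eps^2e^{-t^\gamma}.
\]
The function $N_0-u$ vanishes for $|\tau-t|\le t/4$ and is bounded by $C\eps^2\jp\tau$. By (\ref{psi}), we conclude that
\[
\|N_0^{(n)}(t)-(\psi^{(n)}*N_0)(t)\|\le C^{n+1}\eps^2e^{-t^\gamma}.
\]

\textit{Step 3: low frequencies of the axisymmetric part.} By (\ref{cov}),
\[
y:=\Pi\widetilde w=\sum_{k_r\ne0}w_{(k_r,0)}(\omega)\,e^{ik_r\theta_r}.
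\]
The flow preserves the bracket and $dz$, so
\[
N_0(t)=\int_0^t\!\!\int(f(\tau)-f_U)\,\{e^{(t-\tau)\cL}y,m(\tau)\}\,dz\,d\tau .
\]
By Fubini's theorem,
\begin{equation}\label{low}
(\psi^{(n)}*N_0)(t)=\int_0^\infty\!\!\int(f(\tau)-f_U)\,\{Y_n(t-\tau),m(\tau)\}\,dz\,d\tau,
\end{equation}
where
\[
Y_n(\xi)=\int_0^\infty\psi^{(n)}(\xi-\xi')\,e^{\xi'\cL}y\,d\xi' .
\]
The temporal frequencies of $e^{\xi'\cL}y$ are the numbers $k_r\omega_r$ with $k_r\ne0$. They lie outside the support of $\chi$. Hence the same integral taken over the whole line vanishes, and we also have
\[
Y_n(\xi)=-\int_{-\infty}^0\psi^{(n)}(\xi-\xi')\,e^{\xi'\cL}y\,d\xi' .
\]
Use the first formula for $\xi\le0$ and the second for $\xi>0$. In both cases $|\xi-\xi'|=|\xi|+|\xi'|$. Since $\|e^{\xi'\cL}y\|_{C^1}\le C\jp{\xi'}$, (\ref{psi}) yields
\[
\|Y_n(\xi)\|_{C^1}\le C^{n+1}e^{-c|\xi|^{1/s}} .
\]
Moreover, $\|f(\tau)-f_U\|_\infty=\|h(\tau)\|_\infty\le C\eps$. So (\ref{low}) is bounded by
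\[
C^{n+1}\eps^2\int_0^\infty e^{-c|t-\tau|^{1/s}}e^{-\tau^\gamma}d\tau\le C^{n+1}\eps^2e^{-t^\gamma}.
\]
The three steps prove (\ref{goal}).
\end{proof}

\begin{prop}\label{Q}
The limit $Q(\infty)$ exists and is radial, and $\|Q(\infty)\|+\nn{Q-Q(\infty)}\le C\eps^2$.
\end{prop}

\begin{proof}
The derivative $Q'(t)=\int h(t)\{\overline w,P(t)\}\,dz$ is radial. It comes from the terms of (\ref{bracket}) with $k=0$ and $\tau=t$. Their amplitude is $-i\,m_l\,(bl)\cdot\partial_\omega\overline w$, which vanishes for $l=0$, and their phase is $e^{il\cdot\omega t}$. The computation leading to (\ref{kernel}), now without the integral in $\tau$ and the factor $t-\tau$, gives
\[
\|Q'(t)\|\le C\eps^2\jp t^{-3}e^{-t^\gamma},\qquad\|\cD^nQ'(t)\|\le C\eps^2M_{|n|}\jp t^{\kappa|n|-10}.
\]
The first bound shows that $Q(\infty)$ exists and that $\|Q(t)-Q(\infty)\|\le C\eps^2e^{-t^\gamma}$. The second handles all derivatives, since $\cD^{(n_1,0)}Q=t\,\cD^{(n_1-1,0)}Q'$ for $n_1\ge1$ and $\partial_\varphi Q=0$.
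\end{proof}

\section{Nonlinear stability}

\subsection{Construction of the potential}

Let $\mathcal C$ be the set of real pairs $(U,m)$ such that $U\in B$ is radial, $\|U\|\le\eps_1$ and $\nn m\le\eps$. The numbers $\delta\le\eps_1\le\eps$ will be chosen below. We regard $\mathcal C$ as a subset of the Fr\'echet space $C^\infty(D)\times C^\infty((0,\infty)\times D)$. It is convex and closed. All derivatives are locally bounded on it, so it is compact by the Arzel\`a--Ascoli theorem.

For $(U,m)\in\mathcal C$, solve (\ref{lin}) and form the terms of (\ref{duh}). Define a new pair $(U^*,m^*)$ by
\begin{align}
\bigl(I-\widehat K_0(0)\bigr)U^*&=\Gamma(U)-\widehat K_0(0)U+\int\overline w\,\eta_0\,dz+Q(\infty),\label{map1}\\
m^*-K_U*m^*&=S+N+Q-Q(\infty).\label{map2}
\end{align}
The right hand side of (\ref{map1}) is radial, and $\widehat K_0(0)$ commutes with rotations. Hence $U^*$ is radial.

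\begin{prop}\label{fix}
If $\delta>0$ is small, there are $\eps_1,\eps\le C\delta$ for which the map $(U,m)\mapsto(U^*,m^*)$ has a fixed point in $\mathcal C$.
\end{prop}

\begin{proof}
Combine (\ref{S}), Lemma \ref{static} and Props.\ref{res}, \ref{volt}, \ref{N} and \ref{Q}. There is a constant $C_*\ge1$ such that
\[
\|U^*\|\le C_*\bigl(o(\eps_1)+\delta+\eps^2\bigr),\qquad\nn{m^*}\le C_*(\delta+\eps_1+\eps^2).
\]
Take $\eps_1=3C_*\delta$ and $\eps=3C_*\eps_1$. For small $\delta$, the map sends $\mathcal C$ into itself.

To prove continuity, let $(U_j,m_j)\to(U,m)$ in $\mathcal C$. The coordinates converge in $C^\infty$ by Lemma \ref{coord}. The potentials $m_j(t)$ converge in $C^\infty(D)$ for each $t>0$, with bounds independent of $t$ and $j$. By dominated convergence and Gronwall's inequality, the profiles converge uniformly on bounded time intervals.

Since $w$ is a smooth $B$-valued function, $\Gamma$, $\int\overline w\eta_0\,dz$, $S(t)$, $N(t)$ and $Q(t)$ converge in $B$ for each $t$. Likewise, $K_{U_j}(t)$ converges in operator norm. The uniform bound on $Q'$ gives the convergence of $Q(\infty)$. Thus $U_j^*\to U^*$ in $B$. Gronwall's inequality applied to (\ref{map2}) shows that $m_j^*(t)\to m^*(t)$ in $B$ for each $t>0$. On the compact set $\mathcal C$, this pointwise convergence implies convergence in the Fr\'echet topology. The Schauder--Tychonoff theorem now gives a fixed point.
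\end{proof}

\subsection{Convergence to a stationary disc}

\begin{proof}[Proof of Thm.\ref{main}]
The case $\delta=0$ is trivial. Otherwise, let $(U,m)$ be the fixed point of Prop.\ref{fix}. Adding (\ref{map1}) and (\ref{map2}) and comparing with (\ref{duh}), we find
\begin{equation}\label{self}
\Phi[f(t)]=\Phi[f_0]+U+m(t),\qquad t>0 .
\end{equation}
Hence $m$ is continuous up to $t=0$, and $f$ is a classical solution of (\ref{vlasov}). Compactly supported solutions with a smooth kernel are unique \cite{Dob}, so $f$ is the solution with initial value $f_0+\eta_0$. Its support stays in $Z_U(\T^2\times\overline{G''})\subset\cA$.

By Prop.\ref{profile}, $\|h(t)\|_{C^j}\le C_j\delta\jp t^j$. Also, $\|P(t)\|_{C^j}\le C_j\delta\jp t^je^{-t^\gamma}$. Thus (\ref{prof}) gives
\[
\|\partial_th(t)\|_{C^j}\le C_j\delta\jp t^{2j+2}e^{-t^\gamma}.
\]
So $h(t)$ converges in every $C^j$ to a limit $h_\infty$. Put $g_\infty=f_U+h_\infty$. If the whole construction is carried out with a slightly larger $\gamma<1/s$, the powers of $\jp t$ are absorbed. This gives the estimate in (ii) for the flow of $H_U$.

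Let $f_\infty$ be the average of $g_\infty$ over $\theta$. It is a function of $(H_U,L)$, and $\|f_\infty-f_0\|_\infty\le C\delta$. For a smooth function $\phi$, the Riemann--Lebesgue lemma gives
\[
\int\phi f(t)\,dz=\int(e^{t\cL}\phi)\,g_\infty\,dz+o(1)\longrightarrow\int\phi f_\infty\,dz .
\]
This is the weak convergence in (iii). Take $\phi=W(x,\cdot)$ and let $t\to\infty$ in (\ref{self}). We get $\Phi[f_\infty]=\Phi[f_0]+U$, that is, $H[f_\infty]=H_U$. Hence $f_\infty$ is a stationary disc, and the flow of $H_U$ is the flow $\mathcal T_t$ of (ii). Finally, $\Phi[f(t)]-\Phi[f_\infty]=m(t)$, which proves (i).
\end{proof}

\subsection{Discs in the isochrone halo}

\begin{proof}[Proof of Thm.\ref{iso}]
In the isochrone potential, every orbit with $L>0$ and $E_c(L)<E<0$ has two simple turning points. Its frequencies are \cite{Hen}, \cite[Ch.3]{BT}
\[
\omega_r=(-2E)^{3/2},\qquad\frac{\omega_\varphi}{\omega_r}=\frac12\Bigl(1+\frac L{\sqrt{L^2+4}}\Bigr).
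\]
The first expression depends only on $E$ and the second only on $L$. Both have nonvanishing derivatives, so the frequency map is a diffeomorphism onto its image. Choose a relatively compact neighbourhood $\cO$ of the support of $F$ in this region, and an annulus $D$ whose interior contains the turning points for $\overline{\cO}$. Then (A1)--(A3) hold for the Hamiltonian $H_*=|v|^2/2+V$.

Consider the map $U\mapsto a\,\Phi[F(H_*+U,L)]$, with $F(H_*+U,L)$ set to zero for $x\notin D$. Since $\|\Phi[g]\|\le C\|g\|_{L^1}$, for small $a$ it is a contraction of a small ball of radial functions in $B$. Its fixed point $U_a$ satisfies $\|U_a\|\le Ca$. Thus $f_0=aF(H_*+U_a,L)$ is a stationary disc. Conditions (A2) and (A3) hold for it after a slight shrinking of $\cO$.

Lemmas \ref{coord} and \ref{mix}, applied with $H_*$ in place of $H_0$, hold uniformly in small $a$. They give $\|K(t)\|\le Ca\,e^{-ct^{1/s}}$. Hence $\|\widehat K(\lambda)\|<1$ for $\mathrm{Re}\,\lambda\ge0$ if $a$ is small. Any Gevrey solution of $u=\widehat K(\lambda)u$ belongs to $B$, by Lemma \ref{mix}, and must therefore vanish. So $f_0$ is linearly stable.
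\end{proof}

\end{document}
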